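# The Brownian zero set has a deterministic quasisymmetric type

Claude

*Autonomous unpublished manuscript*

**Abstract.** A quasisymmetric map may change sizes freely, but it distorts shapes by a bounded amount. Random fractals usually contain arbitrarily degenerate pieces, so the classical uniformization theorems do not apply to them. One may still ask whether two independent samples are equivalent to each other. Bonk and Meyer asked this for the continuum random tree, and Miller and Tian gave a negative answer for the Brownian sphere. We give a positive answer for the zero set of Brownian motion. There is a single closed set whose images under quasisymmetric homeomorphisms of the line include almost every Brownian zero set, and almost every stable regenerative set of any given index. The proof applies to a general class of random recursive Cantor sets.

## 1. Introduction

Quasisymmetric maps of the line were identified by Beurling and Ahlfors [6] as the boundary values of quasiconformal maps of the half-plane. They can change the Hausdorff dimension of a set, but they preserve its shape, up to bounded distortion, at every location and scale.

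**Definition 1.1.** An increasing homeomorphism $f$ of $\mathbb R$ is *$H$-quasisymmetric* if
$$\frac1H\le\frac{f(x+t)-f(x)}{f(x)-f(x-t)}\le H\qquad(x\in\mathbb R,\ t>0),$$
and the same holds for $f^{-1}$. Two subsets of $\mathbb R$ are *equivalent* if such a map, for some $H$, takes one onto the other.

David and Semmes [9] showed that every compact, doubling, uniformly perfect and uniformly disconnected metric space is a quasisymmetric copy of the middle-thirds set. Natural random fractals tend to violate hypotheses of this kind. Troscheit [17] and Cai, Li and Mesikepp [8] showed that many of them cannot be uniformized to the usual model spaces.

This leaves the question of whether such a fractal has a quasisymmetric type of its own, that is, whether two independent samples are a.s. equivalent. Bonk and Meyer [7, Problem 9.1] posed it for the continuum random tree. Miller and Tian [12] proved that two independent Brownian spheres are a.s. inequivalent. For Cantor sets with one random ratio per generation, Shiga [16] proved that at most one quasiconformal class has positive probability.

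In this article we settle the question for the Brownian zero set, for which we know of no earlier treatment. The answer is positive, and the type is shared by a large family of random Cantor sets of different dimensions. Our results do not concern the continuum random tree or Shiga's model.

The difficulty lies at the endpoints of gaps. An equivalence must match the sequence of scales seen from each endpoint with the corresponding sequence in the other set. A single such task resembles the rough isometry problem for Poisson processes, studied by Peled [13] and solved by Basu and Sly [5]. Here infinitely many of these tasks are nested in one another, and all must be solved with one constant.

The general theorem of [5] does not suffice for this. It concerns countable alphabets in which all good symbols match, and its tail exponent decreases during the induction. We prove a version that allows arbitrary matching rules and returns a negative moment of exactly the order assumed. We take from [5] the use of conditional matching probabilities and of doubly exponential scales. Crossing a defective strip through a hole goes back to Gács [10]; see also [4]. Testing a rare pattern at many nonoverlapping shifts is done as in [13, Section 5.2].

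Section 2 reduces the problem to random recursive Cantor sets and states the main result. Section 3 contains the deterministic geometry, and Section 4 the estimate for sequences. The main construction is in Section 5.

## 2. Versions of the problem and main result

For $0<\alpha<1$, let $Z_\alpha\subset[0,\infty)$ be the zero set of a Bessel process of dimension $2-2\alpha$ started at $0$. Equivalently, it is the closed range of an $\alpha$-stable subordinator. The Brownian zero set is $Z_{1/2}$.

**Main Question.** Are two independent copies of $Z_\alpha$ a.s. equivalent? If so, does their class depend on $\alpha$?

We pass to a recursive model. A *label* is a triple $(l,g,r)$ of positive numbers with sum $1$. A *tree* $T$ assigns a label $(l_v,g_v,r_v)$ to each finite binary word $v$, and $T_v$ denotes the subtree rooted at $v$. Put $I_\varnothing=[0,1]$. Divide $I_v$, from left to right and in the proportions $l_v:g_v:r_v$, into a closed interval $I_{v0}$, an open gap and a closed interval $I_{v1}$. Let
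$$K(T)=\bigcap_n\bigcup_{|v|=n}I_v .$$

**Definition 2.1.** A law $\nu$ on labels is *admissible* if it is invariant under exchanging $l$ and $r$ and, for some $a\in(0,1)$, it has a density at least $a(lgr)^{1/a}$ and satisfies $\int(lgr)^{-a}\,d\nu<\infty$. A *$\nu$-tree* has i.i.d. labels with law $\nu$.

Let $B_\alpha$ be the zero set of the Bessel bridge of dimension $2-2\alpha$ on $[0,1]$. We use the following classical facts; see [2], [3], [14, Chapter 4] and [15, Chapter XI].

**Proposition 2.1.**

(i) *The gap of $B_\alpha$ containing an independent uniform point divides $[0,1]$ in proportions with density proportional to $l^{\alpha-1}g^{-\alpha}r^{\alpha-1}$. The two remaining parts of $B_\alpha$, rescaled, are copies of $B_\alpha$, independent of each other and of the proportions.*

(ii) *The image of $Z_\alpha\cup\{\infty\}$ under $x\mapsto x/(1+x)$ has the law of $B_\alpha$. So does $Z_\alpha\cap[0,1]$ divided by its maximum.*

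The law in (i) is admissible. Iterating (i) represents $B_\alpha$ as $K(T)$, since the total length of the $n$th generation tends to $0$. Recursive representations of this kind go back to [11]. Our main result is the following.

**Theorem 2.2.** *Let $\nu,\nu'$ be admissible, and let $T,T'$ be an independent $\nu$-tree and $\nu'$-tree. Almost surely, there is a quasisymmetric homeomorphism of $\mathbb R$ that fixes $0$ and $1$ and maps $K(T)$ onto $K(T')$.*

**Corollary 2.3.** *There is a closed set $E$ such that, for each $\alpha\in(0,1)$, the set $Z_\alpha$ is a.s. equivalent to $E$. The same holds, with another set, for $Z_\alpha\cap[0,1]$.*

*Proof.* Take independent copies of $Z_\alpha$ and $Z_{\alpha'}$. Their intersections with $[0,1]$ are a.s. equivalent, by Proposition 2.1 and Theorem 2.2.

For the full sets, apply the theorem to their images under $x/(1+x)$. Extend the resulting map quasiconformally to the sphere [6], and conjugate it by this Möbius map. We obtain a quasiconformal map that fixes $\infty$ and is increasing on $\mathbb R$. Its restriction to $\mathbb R$ is the required equivalence.

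By Fubini's theorem, we may take for $E$ a typical sample of $Z_{1/2}$. Transitivity then covers every $\alpha$. $\square$

**Remark 2.1.** The corollary fails for bi-Lipschitz homeomorphisms of $\mathbb R$, even for two copies $Z,Z'$ with the same index. Indeed, $Z$ has gaps $(x_n,y_n)$ with $y_n/x_n\to\infty$. An $L$-bi-Lipschitz homeomorphism taking $Z$ onto $Z'$ fixes $0$, so $Z'$ would miss every $(Lx_n,y_n/L)$. By scaling, this has probability zero. These gaps also show that $Z$ is not uniformly perfect, so [9] does not apply.

## 3. Linked configurations

We use the following standard properties of quasisymmetric maps [1]. They are closed under composition, and they map intersecting intervals of comparable lengths to intervals of comparable lengths. A quasiconformal map of the plane that restricts to an increasing homeomorphism of $\mathbb R$ is quasisymmetric there. These statements are quantitative. Finally, the $H$-quasisymmetric maps fixing $0$ and $1$ form a compact family.

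In this section $c\in(0,1/10)$ is fixed, and constants may depend on it.

### 3.1. Links

A *configuration* is a list $I_1<\dots<I_m$ of $m\ge2$ disjoint nondegenerate closed intervals, called *pieces*, considered up to increasing affine maps. Let $z_1,\dots,z_{2m-1}$ be the logarithms of the lengths of its pieces and gaps, in order. Its *complexity* is
$$A=m+\sum_i|z_{i+1}-z_i| .$$
It is *$s$-separated* if every gap is at least $s$ times as long as each of its two neighboring pieces. *Separated* means $c$-separated.

For an interval $J$, obtain $J^+$ by adding $c|J|/4$ at each end, and $J^-$ by adding $c|J|/(4+2c)$ at each end. The two components of $J^+\setminus J^-$ are the *margins* of $J$. In a separated configuration with convex hull $I$, we have $|I_j|\le|I|/(1+c)$. Hence the intervals $I_j^+$, which are disjoint, lie in $I^-$.

**Definition 3.1.** An *$H$-link* between separated configurations $(I_j)_{j\le m}$ and $(I'_j)_{j\le m}$, with hulls $I,I'$, is an $H$-quasisymmetric map that agrees outside $I^-$ with the increasing affine map $I\to I'$, and on each $I_j^+$ with the increasing affine map $I_j\to I_j'$.

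Links have three elementary properties.

* **(L1)** The inverse of an $H$-link is an $H$-link. A composition of two $H$-links is a link with constant depending only on $H$.
* **(L2)** If $I_j$ and $I_j'$ are replaced by affine copies of the same separated configuration, the results are separated and are linked by the same map.
* **(L3)** If $I_j$ and $I'_j$ are replaced by two $H$-linked configurations with these hulls, the results are linked with a constant depending only on $H$.

For (L3), use $\varphi\circ\chi^{-1}\circ\psi$, where $\varphi$ and $\psi$ are the outer and inner links and $\chi$ is the affine map $I_j\to I'_j$.

**Lemma 3.1.** *Two separated configurations with equally many pieces and $|z_i-z_i'|\le\Lambda$ for all $i$ are linked, with a constant depending only on $\Lambda$ and $c$.*

*Proof.* Interpolate affinely between the sets on which the link is prescribed. An interval between $I_j^+$ and $I_{j+1}^+$ has between half and all of the length of the corresponding gap. The two remaining intervals, at the ends of $I^-$, have length comparable to $|I|$. The same holds for the other configuration, so the map is bi-Lipschitz with a controlled constant. $\square$

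### 3.2. From links to maps

A *cut* is the set of leaves, listed from left to right, obtained by splitting the root and then splitting finitely many further leaves into their two children. In a tree, a cut $(v_j)$ determines the configuration $(I_{v_j})$, and we apply the terminology above to cuts.

**Definition 3.2.** Fix $H$. Let $T\approx_0T'$ always hold. Write $T\approx_{n+1}T'$ if the trees have $H$-linked separated cuts $(v_j)$ and $(v'_j)$ with $T_{v_j}\approx_nT'_{v'_j}$ for every $j$.

These relations are symmetric, decrease with $n$, and are invariant under reflecting both trees. They are Borel, because there are countably many cuts and being $H$-linked is a closed condition.

**Lemma 3.2.** *If $T\approx_nT'$ for every $n$, then a quasisymmetric map fixing $0$ and $1$ takes $K(T)$ onto $K(T')$.*

*Proof.* Unfolding $T\approx_nT'$ gives nested pairs of pieces $I_u,I'_u$ in generations $0,\dots,n$. In this proof, "child" refers to these generations. Let $\varphi_u$ be the link between the children of $u$, or the affine map $I_u\to I'_u$ if $u$ is in generation $n$. For the root, interpret $I_u^+$ as $\mathbb R$.

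Define $f=\varphi_u$ on $I_u^+\setminus\bigcup_wI_w^-$, where $w$ runs over the children of $u$. The definitions agree on margins, so $f$ is an increasing homeomorphism, and $f(I_w^-)=\varphi_u(I_w^-)$. We bound its constant independently of $n$.

For an interval $J$, let $u=u(J)$ be the deepest node with $J\subset I_u^+$. If $J$ meets $I_w^-$ for a child $w$, it contains a margin of $I_w$. As $\varphi_u$ is affine on $I_w^+$, both $|f(J)|$ and $|\varphi_u(J)|$ are comparable to $|\varphi_u(J\setminus\bigcup_wI_w^-)|$. Thus
$$|f(J)|\asymp|\varphi_{u(J)}(J)| .$$

Now let $J,J'$ be adjacent intervals of equal length. Put $v=u(J\cup J')$, and let $v=w_0,w_1,\dots,w_s=u(J)$ be the line of descent. Fix $i\ge1$. If $J$ misses $I_{w_i}^-$, then $\varphi_{w_i}=\varphi_{w_{i-1}}$ on $J$. Otherwise $J\cup J'$ contains a margin of $I_{w_i}$. In that case $|J|\asymp|I_{w_i}|$, and
$$|\varphi_{w_i}(J)|\asymp|I'_{w_i}|\asymp|\varphi_{w_{i-1}}(J)| .$$
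The second case occurs a bounded number of times, because lengths decrease by a factor of at least $1+c$ in each generation. The same argument applies to $J'$, so
$$|f(J)|\asymp|\varphi_v(J)|\asymp|\varphi_v(J')|\asymp|f(J')| .$$
The inverse map is treated in the same way.

The map $f$ fixes $0$ and $1$ and sends each piece of generation $n$ onto its partner. These pieces cover the respective Cantor sets, meet them, and have length at most $(1+c)^{-n}$. A subsequential limit as $n\to\infty$ is the required map. $\square$

### 3.3. Reducing complexity

For a configuration $\mathcal D$ with $p$ pieces, let $\mathcal D[m_1,\dots,m_p]$ be obtained by dividing its $i$th piece into $2m_i-1$ equal parts, alternately pieces and gaps.

**Lemma 3.3.** *For every $\varepsilon\in(0,1)$ there are $q,H,C$, depending on $\varepsilon$ and $c$, with the following property. Every separated configuration of complexity $A$ is $H$-linked to some $\mathcal D[m_1,\dots,m_p]$, where $m_1=1$, all $m_i\le q$, and $\mathcal D$ is $1$-separated with complexity at most $\varepsilon A+C$.*

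*Proof.* We first reduce the number of pieces, and then the variation of the lengths.

*1. Grouping.* Divide the pieces into groups. Make a division at the first gap, at every $q$th gap, and at every gap whose log-length differs by more than $q$ from that of a neighboring piece. There are $p\le2+A/q$ groups, of sizes $m_i\le q$, and $m_1=1$.

Form $\mathcal D_0$ by keeping the lengths of the dividing gaps and replacing each group by one piece. Give this piece the smallest length among the first piece of the group and the adjacent dividing gaps. Then $\mathcal D_0$ is $1$-separated. Its log-lengths form a subsequence of the original ones, with repetitions, so their total variation is at most $A$.

Within a group, log-lengths differ by at most $2q^2$. By separation and Lemma 3.1, the original configuration is linked to $\mathcal D_0[m_1,\dots,m_p]$. By (L1) and (L2), it remains to link $\mathcal D_0$ to a suitable $\mathcal D$.

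*2. Enlarging isolated runs.* Let $I$ be the hull of $\mathcal D_0$, and put $\kappa=c/10$ and $\theta=\varepsilon/2$. A *run* $B\ne I$ is the hull of one or more consecutive pieces. Put $r_B=2|B|$, and let $R_B$ be $\kappa$ times the length of the shortest gap adjacent to $B$. Call $B$ *isolated* if $r_B<R_B$. In that case choose an endpoint $x_B$ of $B$, taking an endpoint of $I$ when possible, and consider the annulus
$$\{w\in\mathbb C:\ r_B<|w-x_B|<R_B\}.$$

Two isolated runs are nested or disjoint, since otherwise each would contain a gap adjacent to the other. Disjoint isolated runs have disjoint outer discs. If $B'\subsetneq B$, then $R_{B'}\le\kappa|B|$, so the outer disc of $B'$ lies in the inner disc of $B$. Hence the annuli are disjoint. They avoid $J^+$ for every piece $J$, and the outer discs meet $\mathbb R$ only within $I^-$.

Let $\psi_B$ be the identity outside the outer disc, the map
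$$w\mapsto x_B+(w-x_B)\big(|w-x_B|/R_B\big)^{\theta-1}$$
on the annulus, and the dilation about $x_B$ by $(R_B/r_B)^{1-\theta}$ on the inner disc. Compose these maps, applying those of smaller runs first. The result $\psi$ is $1/\theta$-quasiconformal, because each point undergoes at most one nonconformal step. It fixes the endpoints of $I$, is the identity on $\mathbb R\setminus I^-$, and is affine on each $J^+$.

For each piece or gap $F$ of $\mathcal D_0$, put
$$z'_F=\log|F|+(1-\theta)\sum_{\text{isolated }B\supset F}\log(R_B/r_B).$$
Let $\mathcal D$ have these log-lengths. For a piece, $|\psi(F)|=e^{z'_F}$. For a gap, this holds up to a factor in $[1-4\kappa,1+4\kappa]$, since the runs not containing $F$ move each endpoint of $F$ within a disc of radius at most $\kappa|F|$. We show next that $\mathcal D$ is $1$-separated. Then $\psi$ and Lemma 3.1 link $\mathcal D_0$ to $\mathcal D$.

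*3. The new complexity.* Let $J$ be a piece and $G$ an adjacent gap. Consider the isolated runs containing $J$ but not $G$. Their intervals $(r_B,R_B)$ are disjoint subintervals of $(|J|,|G|)$. Hence
$$e_{J,G}:=\log\frac{|G|}{|J|}-\sum_B\log\frac{R_B}{r_B}\ \ge0,\qquad z'_G-z'_J=\theta\log\frac{|G|}{|J|}+(1-\theta)e_{J,G}.$$
In particular, $\mathcal D$ is $1$-separated.

For $|J|<s<|G|$, let $B(s)$ be the largest run containing $J$ whose gaps all have length at most $s$. If $|B(s)|<\kappa s/2$, this run is isolated and $\kappa s\in(r_{B(s)},R_{B(s)})$. Therefore
$$e_{J,G}\le\int_{|J|}^{|G|}\mathbf 1\{|B(s)|\ge\kappa s/2\}\,\frac{ds}s .$$
For fixed $s$, distinct runs $B(s)$ are disjoint, and each arises from at most two pairs $(J,G)$. All their pieces and gaps have length at most $s$. Thus
$$\sum_{J,G}e_{J,G}\le\frac4\kappa\int_0^\infty\sum_{F:\,|F|\le s}|F|\,\frac{ds}{s^2}=\frac4\kappa(2p-1).$$
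The complexity of $\mathcal D$ is at most $\theta A+(1+8/\kappa)(2+A/q)$. Taking $q$ large finishes the proof. $\square$

## 4. Matching two random sequences

Let $X=(X_i)_{i\in\mathbb Z}$ and $Y=(Y_j)_{j\in\mathbb Z}$ be independent i.i.d. sequences in arbitrary measurable spaces. For each $(p,q)\in\{(1,1),(1,2),(2,1)\}$, fix a measurable rule. It declares the bond from $(i,j)$ to $(i+p,j+q)$ open or closed according to
$$(X_{i+1},\dots,X_{i+p};\,Y_{j+1},\dots,Y_{j+q}).$$
Write $x\to y$ if an oriented open path leads from $x$ to $y$.

Let $s_i$ be the probability, given $X_i$, that a diagonal bond ending in column $i$ is open. Define $s'_j$ in the same way given $Y_j$. Fix $\beta=500$. The model is *$\delta$-regular* if each bond is closed with probability at most $\delta$, and
$$\mathbb E\,s_1^{-\beta}\le1+\delta,\qquad\mathbb E\,(s_1')^{-\beta}\le1+\delta .$$

Let $\sigma(i,i')$ be the probability, given $X$, that $(i,0)$ is joined to some site of column $i'$. Let $\sigma(i,\infty)$ be the probability, given $X$, that an infinite open path starts at $(i,0)$.

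**Theorem 4.1.** *There are absolute constants $\delta>0$ and $C_0$ such that every $\delta$-regular model has the following properties.*

(i) *There is an integer $\tau\ge0$, determined by $X_1,X_2,\dots$, such that*
$$\sigma(\tau,\infty)\ge\tfrac12,\qquad\mathbb E\big[(1+\tau)\,\sigma(0,\infty)^{-\beta}\big]\le C_0 .$$

(ii) *The probability that an open path of $\ell$ steps starts at the origin, but no infinite one does, is at most $C_0/\ell$.*

In the proof, $C$ denotes absolute constants. We take $L_0$ large, and then $\delta$ small in terms of $L_0$.

### 4.1. A renewal argument

Let $\Gamma_\ell=\{j:(0,0)\to(\ell,j)\}$. The estimate that we shall prove by induction is
$$\mathbb P\big(1\le|\Gamma_\ell|<\ell^{1/10}\big)\le\ell^{-6}.\tag{4.1}$$

Given $X$, the successive elements of $\Gamma_\ell$ are stopping times for $Y$. Restarting from the lowest one gives
$$\sigma(0,\ell')\ge\sigma(0,\ell)\,\sigma(\ell,\ell')\qquad(\ell\le\ell'\le\infty).\tag{4.2}$$
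Define
$$\zeta=\inf\Big\{\ell\ge1:\sigma(0,\ell)<\frac12+\frac1{2(\ell+1)}\Big\},\qquad u_\ell=\mathbb E\big[\sigma(0,\ell)^{-\beta};\,\zeta=\ell\big],$$
and let $d_\ell=\mathbb P(\Gamma_\ell\ne\varnothing,\ \Gamma_{\ell+1}=\varnothing)$. Note that $\zeta$ is a stopping time for $X$.

**Lemma 4.2.** *Suppose that (4.1) holds for $L_0^2\le\ell<n$, where $n\le\infty$. Then $d_\ell\le2\ell^{-6}$ in this range, and*
$$\sum_{\ell\le n}\ell u_\ell\le\tfrac12,\qquad\mathbb E\,\sigma(0,\ell)^{-\beta}\le2^{\beta+1}\quad\text{for all integers }0\le\ell\le n .$$

*Proof.* Test the diagonal bonds leaving $\{\ell\}\times\Gamma_\ell$ in increasing order. Given $X$ and the earlier tests, each succeeds with probability $s=s_{\ell+1}$. The first test shows that $d_\ell\le\delta$ for all $\ell$.

Now let $L_0^2\le\ell<n$. Put $m=\ell^{1/10}$ and $P=\mathbb P(|\Gamma_\ell|\ge m,\ \Gamma_{\ell+1}=\varnothing\mid X)$. Then
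$$P\le(1-s)^m,\qquad\sigma(0,\ell+1)\ge msP.\tag{4.3}$$
The second inequality follows by summing over the index of the first successful test. The first, with (4.1) and Markov's inequality, gives
$$d_\ell\le\ell^{-6}+\mathbb P(s<\ell^{-1/20})+e^{-\ell^{1/20}}\le2\ell^{-6}.$$

For any $\ell\ge0$, on $\{\zeta=\ell+1\}$ we have
$$\sigma(0,\ell)\ge\tfrac12,\qquad\sigma(0,\ell+1)\ge\tfrac s2,\qquad\sigma(0,\ell)-\sigma(0,\ell+1)\ge\frac1{2(\ell+2)^2}.$$
The last difference is at most $\mathbb P(\Gamma_\ell\ne\varnothing,\Gamma_{\ell+1}=\varnothing\mid X)$. Hence $\mathbb P(\zeta=\ell+1)\le2(\ell+2)^2d_\ell$. For $\ell<L_0^2$, it follows that
$$u_{\ell+1}\le2^\beta\big(\mathbb P(\zeta=\ell+1)+\delta\big)\le C(\ell+2)^2\delta .$$

For $L_0^2\le\ell<n$, consider the event that $\mathbb P(1\le|\Gamma_\ell|<m\mid X)>1/4$. It has probability at most $4\ell^{-6}$ and is independent of $s$. Outside it, on $\{\zeta=\ell+1\}$, we have $P\ge1/4-\sigma(0,\ell+1)$. Then (4.3) gives $\sigma(0,\ell+1)\ge\min(1,ms)/8$. Consequently,
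$$u_{\ell+1}\le2^{\beta+3}\ell^{-6}+8^\beta\big(\mathbb P(\zeta=\ell+1)+2m^{-\beta}\big)\le C\ell^{-4}.$$
Our choice of $L_0$ and $\delta$ now gives the bound on $\sum\ell u_\ell$.

Finally, put $a_\ell=\mathbb E\,\sigma(0,\ell)^{-\beta}$. Applying (4.2) at $\zeta$ gives $a_\ell\le2^\beta+\sum_{t\le\ell}u_ta_{\ell-t}$. Since $a_0=1$, induction yields $a_\ell\le2^{\beta+1}$. $\square$

### 4.2. Induction on scales

Put $L_{k+1}=L_k^{3/2}$ and $\rho_k=3/2+2^{-k-1}$. Distances are in the maximum norm. Let $\mathcal K(\rho)$ be the cone of vectors with positive coordinates and slope in $[1/\rho,\rho]$.

A site is *$L$-forward* if an open path of $\lceil L\rceil$ steps starts there, *$L$-backward* if one ends there, and *$L$-central* if both hold. A site $x$ is *$k$-faulty* if one of the following occurs.

* **(F1)** No $L_k$-central site lies within distance $L_k^{0.9}$ of $x$.
* **(F2)** The site $x$ is $L_k$-forward, and $x\not\to y$ for some $L_k$-backward $y$ with $y-x\in\mathcal K(\rho_k)$ and $L_k\le|y-x|\le3L_k$.

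This event depends only on the terms of $X$ and $Y$ within $5L_k$ of the respective coordinates of $x$.

**Lemma 4.3.** *Let $L=L_k$. Suppose that $x$ is $L$-forward, $y$ is $L$-backward, $|y-x|\ge10L$ and $y-x\in\mathcal K(\rho_k-L^{-0.05})$. If no $k$-faulty site lies within distance $L$ of the segment $[x,y]$, then $x\to y$.*

*Proof.* Divide the segment into equal parts of length between $2L$ and $2.5L$. Choose an $L$-central site within $L^{0.9}+1$ of each interior division point. This changes the slopes by $O(L^{-0.1})$. Since (F2) fails at $x$ and at the chosen sites, consecutive sites are joined. $\square$

*Proof of Theorem 4.1.* We show by induction on $k$, for all $\delta$-regular models at once, that
$$\mathbb P(\text{the origin is }k\text{-faulty})\le L_k^{-30},\tag{4.4}$$
and that (4.1) holds for $L_0^2\le\ell<L_k^2$.

Every integer vector in $\mathcal K(2)$ is a sum of allowed steps. Thus the origin is not $0$-faulty if all bonds within distance $5L_0$ are open. This gives the case $k=0$ when $\delta$ is small.

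Assume the statement for $k$. Write $L=L_k$, $L'=L^{3/2}$ and $b=\lceil100L\rceil$.

*1. Holes.* A *hole at $(i,j)$* is an open path from $\{i\}\times[j,j+L^{1.2}]$ to column $i+b$. By Lemma 4.2, $\sigma(i,i+b)\ge L^{-0.1}$ except with probability $CL^{-50}$. Given $X$, attempts from starting points spaced $2b$ apart are independent. Hence
$$\mathbb P(\text{no hole at }(i,j))\le CL^{-50}.\tag{4.5}$$
The same holds with the coordinates exchanged.

*2. Proof of (4.1) for $L^2\le\ell<L^3$.* Except with probability $CL^{-24}\le\ell^{-6}$, no site within $3\ell$ of the origin is $k$-faulty, and there is a hole at every $(\ell-b,j)$ with $0.9\ell\le j\le1.1\ell$.

Take values of $j$ spaced $\lceil2L^{1.2}\rceil$ apart. Their holes end at more than $\ell^{1/10}$ distinct $L$-backward sites of column $\ell$, all in $\mathcal K(5/4)$. If $\Gamma_\ell\neq\varnothing$, the origin is $L$-forward, and Lemma 4.3 joins it to all these sites.

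*3. Crossing one defective strip.* Let $Q$ be the box of radius $10L'$ about the origin. Consider the event that

* no two $k$-faulty sites of $Q$ differ by more than $10L$ in both coordinates, and
* there are holes of both orientations at every site of $Q$.

By independence and (4.5), it fails with probability at most $CL^{6-60}+CL^{3-50}\le(L')^{-30}$. We work on this event.

All $k$-faulty sites of $Q$ lie within $20L$ of one row or one column. Indeed, suppose two of them differ by more than $20L$ horizontally. Every other one differs by more than $10L$ horizontally from one of these two, and so is within $20L$ of the row of the first. By symmetry, assume that they all lie within $20L$ of column $i_0$.

We claim that $x\to y$ whenever the following hold:

* $x$ is $L$-forward and $y$ is $L$-backward;
* both lie within $9L'$ of the origin and at distance at least $L^{1.3}$ from column $i_0$;
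* $|y-x|\ge10L$ and $y-x\in\mathcal K(\rho_k-L^{-0.04})$.

If $x$ and $y$ are on the same side of column $i_0$, this is Lemma 4.3. Otherwise take a hole at a site of column $i_0-\lceil50L\rceil$ within distance $1$ of $[x,y]$. Let $x'$ be its site $\lceil L\rceil$ steps after the start, and $y'$ its site $\lceil L\rceil$ steps before the end.

Then $x'$ is $L$-backward, $y'$ is $L$-forward and $x'\to y'$. These two sites lie on opposite sides of column $i_0$, at distance at least $45L$ from it. They are within $2L^{1.2}$ of the point where $[x,y]$ meets that column. The slopes of $x'-x$ and $y-y'$ therefore differ from that of $y-x$ by $O(L^{-0.1})$. Lemma 4.3 gives $x\to x'$ and $y'\to y$, proving the claim.

*4. The origin is not $(k+1)$-faulty on this event.* To exclude (F1), choose three diagonal sites whose coordinates are within $4L^{1.3}$ of $-3L'$, $0$ and $3L'$, and at least $1.5L^{1.3}$ from $i_0$. Each has an $L$-central site within distance $L^{0.9}$. The claim joins these three sites in order. The middle one is therefore $L'$-central, and it lies within $5L^{1.3}\le(L')^{0.9}$ of the origin.

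To exclude (F2), suppose that the origin is $L'$-forward, and let $y$ be $L'$-backward with $y\in\mathcal K(\rho_{k+1})$ and $L'\le|y|\le3L'$. Among the first $3L^{1.3}$ sites of the path leaving the origin, choose one at distance at least $L^{1.3}$ from column $i_0$. Do the same among the last $3L^{1.3}$ sites of the path entering $y$. This changes the slope by $O(L^{-0.2})$, while $\rho_k-\rho_{k+1}\ge2L^{-0.04}$. The claim joins the two chosen sites, so the origin is joined to $y$. This completes the induction.

*5. Conclusion.* Lemma 4.2 now applies with $n=\infty$. The probability in (ii) is at most $\sum_{t\ge\ell}d_t$, which proves (ii).

For (i), restart the definition of $\zeta$ at time $\zeta$, and repeat until the waiting time is infinite. This happens a.s., since $\mathbb P(\zeta<\infty)\le\sum u_\ell\le1/2$. Let $\tau$ be the last starting time. Then $\sigma(\tau,t)\ge1/2$ for all $t\ge\tau$, so $\sigma(\tau,\infty)\ge1/2$ by Fatou's and König's lemmas. By (4.2),
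$$\mathbb E\big[(1+\tau)\sigma(0,\infty)^{-\beta}\big]\le2^\beta\sum_{m\ge0}\ \sum_{t_1,\dots,t_m}\Big(1+\sum_it_i\Big)\prod_iu_{t_i}\le2^\beta\sum_{m\ge0}(1+m)2^{-m}.\qquad\square$$

## 5. The main construction

Fix admissible laws $\nu,\nu'$. A *random tree* has one of these two label laws, and constants may depend on both. The separation parameter $c$ will be chosen late, so dependence on it is now stated explicitly.

Call a label *mild* if $l,g,r\ge c$. Let $\gamma$ be the larger of the two probabilities that a label is not mild. Then $\gamma\to0$ as $c\to0$. A cut produced by splitting only vertices with mild labels is separated.

### 5.1. Cutting a tree into blocks

Call a piece *crowded* if it is more than $1/c$ times as long as a neighboring gap. Start with the cut consisting of all vertices of depth $d\ge1$, and repeatedly split the leftmost crowded piece. When none remains, we have a separated cut $V_d$. Let $A_d$ be its complexity.

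The procedure reads only the labels of split vertices. Given these, the subtrees rooted in $V_d$ are independent copies of the original random tree.

**Lemma 5.1.** *There are $\lambda>0$ and $C_1$ such that, for all sufficiently small $c$ and all $d$, the procedure terminates a.s. and*
$$\mathbb E\,e^{\lambda A_d}\le C_1^{2^d}.$$

*Proof.* For a label, put $w=\log(1/(lgr))$ and $t=\min\{1,\log(1/l),\log(1/r)\}>0$. A split adds one piece and increases the variation of the log-lengths by at most $2w$. Hence $A_d\le2W$, where $W$ is the sum of $1+w$ over all split vertices.

Put $b=\frac12\log(1/c)\ge1$. For the current cut, define
$$\Phi=\sum\Big(\log\frac{|J|}{|G|}-b\Big)_+,$$
summing over adjacent pieces $J$ and gaps $G$. A split does not increase the existing terms, and it creates two new terms with sum at most $2(w-b)_+$. If the split piece is crowded, one existing term exceeds $b$ and decreases by at least $t$.

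Let $a$ be as in Definition 2.1, and put $\mu=a/4$. By dominated convergence,
$$\mathbb E\exp\big(2\lambda(1+w)-\mu t+2\mu(w-b)_+\big)\longrightarrow\mathbb E\,e^{-\mu t}<1$$
as $\lambda\to0$ and $b\to\infty$. Fix $\lambda\le a/4$ so that the left side is at most $1$ for all large $b$.

After the initial $2^d-1$ splits, the running value of $\exp(2\lambda W+\mu\Phi)$ is then a supermartingale. Each initial split multiplies its expectation by at most $C_1:=\mathbb E\,e^{1+aw}$. Fatou's lemma gives $\mathbb E\,e^{2\lambda W}\le C_1^{2^d}$, which also proves termination. $\square$

A vertex $0^m$, $m\ge1$, is a *marker* if the label of its parent satisfies $g\ge cl$. The first vertex of $V_1$ is the first marker. The first *block* of a tree consists of all its labels outside the subtree rooted at this marker. The second block is the first block of that subtree, and so on. The blocks of a random tree are i.i.d.

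### 5.2. Finding a partner for a block

We first estimate the probability of seeing prescribed lengths.

**Lemma 5.2.** *There is a constant $C_2$ with the following property. For every $1$-separated configuration $\mathcal D$ of complexity $D$, there is a cut with first vertex $0$ whose lengths in a random tree agree with those of $\mathcal D$, up to scaling and factors in $[1,e]$, with probability at least $e^{-C_2D}$.*

*Proof.* Let $\mathcal D$ have pieces $J_1,\dots,J_p$, gaps $G_1,\dots,G_{p-1}$ and hull $I$. Any way of recursively splitting $\mathcal D$ at its gaps determines a cut, and labels $(l_v,g_v,r_v)$ at the $p-1$ split vertices. We choose a splitting for which $\prod l_vg_vr_v\ge e^{-CD}$, with $C$ absolute.

Split first at $G_1$. Every piece and gap has length at least $e^{-D}|I|/(2p)$, so $g_\varnothing\ge e^{-D}/(2p)$.

For the other splits, choose a gap of the current run with probability proportional to its length. Gaps occupy at least a third of any run with two or more pieces. Each outcome thus has probability at most $\prod_{v\ne\varnothing}3g_v$. There are at most $4^p$ outcomes, so one of them has $\prod_{v\ne\varnothing}g_v\ge12^{-p}$. For this splitting, telescoping gives
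$$\prod_vl_vr_v=\Big(\prod_vg_v\Big)\frac{|J_p|}{|I|}\prod_{i<p}\frac{|J_i|}{|G_i|}\ge\Big(\prod_vg_v\Big)\frac{e^{-2D}}{2p}.$$
Since $p\le D$, the desired bound follows.

Now consider this cut in a random tree. In the coordinates $(\log(l/g),\log(r/g))$, a label has density at least $a(lgr)^{1+1/a}$. The map from these coordinates at the split vertices to the differences $(z_i-z_1)_{i\ge2}$ of log-lengths is a volume-preserving bijection. To see this, use successively at each split that
$$(z_1,z_2,z_3)\mapsto\big(\log(e^{z_1}+e^{z_2}+e^{z_3}),\ z_1-z_2,\ z_3-z_2\big)$$
has Jacobian of absolute value $1$, and then factor out the overall scale.

Require each difference to exceed its value in $\mathcal D$ by a number in $[0,1]$. This is a set of volume $1$, on which each component of each label is within a factor $e$ of its prescribed value. Its probability is at least $\prod_va(e^{-3}l_vg_vr_v)^{1+1/a}\ge e^{-C_2D}$. $\square$

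Together with Lemma 3.3, this makes the exponential cost of a configuration as small as we wish.

**Lemma 5.3.** *Let $\eta\in(0,1)$, and let $c$ be so small that $1-\gamma\ge e^{-\eta/2}$. There is $H_1=H_1(c,\eta)$ with the following property. For every separated configuration $\mathcal C$ of complexity $A$, there is a deterministic cut with first vertex $0$ that is separated and $H_1$-linked to $\mathcal C$ in a random tree with probability at least $e^{-\eta A}$.*

*Proof.* We may assume $C_2\ge1$. Apply Lemma 3.3 with $\varepsilon=\eta/(4C_2)$, and then Lemma 5.2 to the resulting $\mathcal D$. If $A$ exceeds a constant $A_*(c,\eta)$, the event of Lemma 5.2 has probability at least $e^{-\eta A/2}$.

Subdivide the $i$th piece of that cut by $m_i-1$ further splits, and require their labels to be mild. This has conditional probability at least $e^{-\eta A/2}$. The new cut is separated, and its first vertex is still $0$. Its lengths agree with those of $\mathcal D[m_1,\dots,m_p]$ up to factors depending only on $c$ and $q$. Lemma 3.1 and (L1) link it to $\mathcal C$.

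If $A\le A_*$, take any cut with first vertex $0$ and the right number of pieces, and require all its splits to be mild. Then Lemma 3.1 applies directly. $\square$

We enlarge $H_1$ so that it also links any two cuts of two pieces, and any two cuts of three pieces, produced by mild splits.

### 5.3. The construction

Let $T,T'$ be as in Theorem 2.2, and put
$$S_n(T)=\mathbb P(T\approx_nT'\mid T),\qquad S_n'(T')=\mathbb P(T\approx_nT'\mid T').$$

**Theorem 5.4.** *For every sufficiently small $\eta>0$, there are $c$ and $H$ such that, for all $n$,*
$$\mathbb E\,S_n^{-\beta}\le1+\eta,\qquad\mathbb E\,(S'_n)^{-\beta}\le1+\eta.\tag{5.1}$$

*Proof of Theorem 2.2.* Since $1-x\le x^{-\beta}-1$ on $(0,1]$, (5.1) gives $\mathbb P(T\approx_nT')\ge1-\eta$. These events decrease with $n$. By Lemma 3.2, the required map exists with probability at least $1-\eta$, and $\eta$ is arbitrarily small. $\square$

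*Proof of Theorem 5.4.* Let $\delta$ and $C_0$ be as in Theorem 4.1. Take $\eta<1$ so small that
$$2(\beta+1)\eta\le\lambda,\qquad C_1^{2(\beta+1)\eta/\lambda}\le1+\delta,\qquad4\eta\le\delta .$$
We shall choose integers $M_1$, $R$ and $M\ge M_1$, in this order, and put $N=4RM$. We then choose $c$ so small that Lemmas 5.1 and 5.3 apply and $(N+1)\gamma\le1/8$. Last, we choose $H\ge H_1$. No choice will depend on $n$.

The case $n=0$ is trivial. Assume (5.1) for $n$. By symmetry, it suffices to bound the moment of $S:=S_{n+1}(T)$. The argument has five parts.

*1. Matching along a ray.* Let $U,U'$ be an independent $\nu$-tree and $\nu'$-tree, with blocks $X_1,X_2,\dots$ and $Y_1,Y_2,\dots$. Extend these sequences to $\mathbb Z$ by independent copies. Declare the bond from $(0,0)$ to $(p,q)$ open if $U,U'$ have $H_1$-linked separated cuts such that

* their first vertices are the $p$th marker of $U$ and the $q$th marker of $U'$, and
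* the subtrees at all other corresponding vertices are related by $\approx_n$.

This depends only on $X_1,\dots,X_p$ and $Y_1,\dots,Y_q$. Define the other bonds by translation.

We check that the model is $\delta$-regular. Apply Lemma 5.3 to the cut $V_1=(v_j)$ of $U$. The partner cut is separated and has first vertex $0$, so $0$ is the first marker of $U'$. The subtrees below it are independent of its lengths. Thus
$$s_1\ge e^{-\eta A_1}\prod_{j\ge2}S_n(U_{v_j}).$$
By (5.1), Lemma 5.1 and Jensen's inequality,
$$\mathbb E\,s_1^{-\beta}\le\mathbb E\,e^{(\beta+1)\eta A_1}\le1+\delta.$$
The same holds for $s_1'$. In particular, a diagonal bond is closed with probability at most $\delta$.

For the step $(2,1)$, use the cuts $(00,01,1)$ and $(0,10,11)$. The bond is open if four labels are mild and two pairs of subtrees are related. This fails with probability at most $4\gamma+2\eta\le\delta$. The step $(1,2)$ is symmetric.

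Suppose there is an infinite open path from the origin. Each of its sites determines a pair of subtrees, rooted at the corresponding markers, or at the roots in the case of the origin. Induction on $m\le n+1$ shows that all these pairs satisfy $\approx_m$.

*2. Shifting the root.* Encode a tree by its root label and a sequence of *letters* $(\xi_i)_{i\in\mathbb Z}$. For $i\ge1$, the letter $\xi_i$ consists of the label at $0^i$ and the subtree at $0^i1$. The letter $\xi_{1-i}$ consists of the reflected label at $1^i$ and the subtree at $1^i0$. The letters are i.i.d., by the symmetry of the label law.

Write $\xi_i,\xi_i'$ for the letters of $T,T'$. Let $T'^{(h)}$ have the root label of $T'$ and the letters $(\xi'_{i+h})_i$. It has the same law as $T'$.

Apply Part 1 to the left subtrees of $T$ and $T'^{(h)}$, and also to their reflected right subtrees. Let $F_h$ be the event that both models have an infinite open path from the origin. Write $\sigma^\pm$ and $\tau^\pm$ for the values of $\sigma(0,\infty)$ and $\tau$ in the two models, with $+$ for the left one. The pairs $(\sigma^+,\tau^+)$ and $(\sigma^-,\tau^-)$ are independent functions of $T$, and they do not depend on $h$.

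If $H$ is large enough in terms of $c,H_1,N$, the following holds.

> **(∗)** Let $0\le h\le N$. If $F_h$ occurs, and both root labels and the labels of $\xi'_1,\dots,\xi'_h$ are mild, then $T\approx_{n+1}T'$.

To prove this, start with the link between the cuts $(0,1)$ of $T$ and $T'^{(h)}$. Merge into it, by (L3), the links of the first $N$ steps of the path in the right model. We obtain linked cuts whose corresponding subtrees all satisfy $\approx_n$.

The cut obtained in $T'^{(h)}$ refines
$$(0,\ 10,\ 110,\ \dots,\ 1^h0,\ 1^{h+1}).$$
The latter carries the same subtrees, in the same order, as the cut
$$(0^{h+1},\ 0^h1,\ \dots,\ 01,\ 1)$$
of $T'$. Both displayed cuts arise from $h+1$ mild splits, so Lemma 3.1 links them. By (L2), this link transfers the refinement to $T'$. Now (L1) proves (∗).

*3. The mean of $S$.* For $h\in\{4R,8R,\dots,4RM_1\}$, let $G_h$ be the event that the labels of $\xi'_{h+i}$ are mild for $-2R<i\le2R$, and that both models at shift $h$ have an open path of $R$ steps from the origin.

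A mild letter at the start of a block forms the whole block. Hence, given $T$, the event $G_h$ depends only on the $4R$ letters just named. These events are thus conditionally independent, and each has conditional probability at least $\sigma^+\sigma^--4R\gamma$. The probability that none occurs is at most
$$\mathbb E(1-\sigma^+\sigma^-)^{M_1}+4RM_1\gamma\le C_0^2/M_1+N\gamma,$$
where we used $(1-x)^{M_1}\le1/(M_1x)$. By Theorem 4.1(ii), $\mathbb P(G_h\setminus F_h)\le2C_0/R$. Therefore (∗) gives
$$\mathbb E(1-S)\le\frac{C_0^2}{M_1}+\frac{2C_0M_1}R+(2N+2)\gamma.\tag{5.2}$$

*4. Small values of $S$.* Let $\mathcal W$ be the event that the root label of $T$, or the label of some $\xi_i$ with $-R<i\le R$, is not mild. We distinguish three cases.

(a) *The event $\mathcal W$ occurs.* Lemma 5.3, applied to the cut $V_{R+1}$ of $T$, gives
$$S\ge e^{-\eta A_{R+1}}\prod_{v\in V_{R+1}}S_n(T_v).$$
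The event $\mathcal W$ is determined by labels read in constructing this cut. By (5.1), Lemma 5.1 and the Cauchy–Schwarz inequality,
$$\mathbb E[S^{-\beta};\mathcal W]\le\mathbb E\big[e^{(\beta+1)\eta A_{R+1}};\mathcal W\big]\le C_1^{2^R}\sqrt{(2R+1)\gamma}.\tag{5.3}$$

(b) *The event $\mathcal W$ fails and $\max(\tau^+,\tau^-)>R$.* Using (∗) with $h=0$, we have $S\ge\sigma^+\sigma^-/2$. By Theorem 4.1(i), this case contributes to $\mathbb E\,S^{-\beta}$ at most
$$2^{\beta+1}C_0^2/R.\tag{5.4}$$

(c) *The event $\mathcal W$ fails and $\tau^+,\tau^-\le R$.* Condition on $T$. For $h\in\{4R,8R,\dots,4RM\}$, let $D_h$ be the following event: for every $-\tau^-<i\le\tau^+$, the letter $\xi'_{h+i}$ has a mild label, and its subtree is related by $\approx_n$ to that of $\xi_i$.

These $M$ events are independent. Their common probability $p$ satisfies
$$p\ge\pi:=4^{-R}\prod_{-R<i\le R}S_n(\text{subtree of }\xi_i).$$
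On $D_h$, the first $\tau^+$ and $\tau^-$ diagonal bonds of the two models are open. The letters beyond them are unconditioned. Since $\sigma(\tau,\infty)\ge1/2$ in each model, $F_h$ has conditional probability at least $1/4$.

Given $D_h$, the root label of $T'$ and the labels of $\xi'_1,\dots,\xi'_N$ are all mild except with probability at most $1/8$. Let $\mathcal N$ count the shifts $h$ for which $D_h$, $F_h$ and this mildness condition all hold. Then
$$\mathbb E[\mathcal N\mid T]\ge Mp/8,\qquad\mathbb E[\mathcal N^2\mid T]\le Mp+(Mp)^2 .$$
By (∗) and the second moment method, $S\ge\min(1,M\pi)/128$. So the part of this case on which $S<1/128$ contributes at most
$$(128/M)^\beta\,\mathbb E\,\pi^{-\beta}\le(128/M)^\beta\,4^{(\beta+1)R}.\tag{5.5}$$

*5. Choice of constants.* On $[1/128,1]$, convexity gives $x^{-\beta}\le1+2\cdot128^\beta(1-x)$. Combining this with (5.2)–(5.5), we obtain
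$$\mathbb E\,S^{-\beta}\le1+2\cdot128^\beta\Big(\frac{C_0^2}{M_1}+\frac{2C_0M_1}R+(2N+2)\gamma\Big)+\frac{2^{\beta+1}C_0^2}R+\frac{128^\beta4^{(\beta+1)R}}{M^\beta}+C_1^{2^R}\sqrt{(2R+1)\gamma}.$$
The constants $C_0$ and $C_1$ depend neither on $c$ nor on $n$. Choose $M_1$, then $R$, then $M$ sufficiently large, and then $c$ sufficiently small, so that the right side is at most $1+\eta$. Finally choose $H$ as required for (∗). This proves (5.1) for $n+1$. $\square$
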